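\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ve}{\varepsilon}
\newcommand{\TT}{\mathbf T}
\newcommand{\RR}{\mathbf R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FE}{\mathsf E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Weak universality for reacting particle systems\\ in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Brownian particles that are created and destroyed by finite-range reactions, in a random environment with power-law correlations. Near a degenerate stable zero of the mean-field reaction term, we prove that the density fluctuations converge to the dynamical $\Phi^{k+1}$ model with long-range correlated noise. In dimensions $d\geq4$ the result covers the whole subcritical regime. It comes with a polynomial rate and holds up to polynomially long times. The particle density and the reaction range stay of order one, and we assume neither reversibility nor a symmetry between high and low density. The main tool is an expansion of conditional moments whose initial layer is resummed scale by scale, so that it can be restarted from a single particle configuration arbitrarily close to criticality.
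\end{abstract}

\noindent{\small\textit{Keywords.} Singular SPDEs; Weak universality; Interacting particle systems; Long-range correlated noise; Flow equation.}

\noindent{\small\textit{MSC classification.} Primary: 60K35; 60H17. Secondary: 82C22.}

\tableofcontents

\section{Introduction}

Let Brownian particles move independently in a $d$-dimensional torus of side $1/\ve$, at a density close to one, and let them take part in finitely many reactions $pA\to qA$. Whenever $p$ particles are within a bounded distance of each other, they are replaced by $q$ particles nearby, at a rate proportional to a small parameter $\lambda$. At the mean-field level the density solves $(\partial_t-\Delta)\rho=\lambda F(\rho)$ for a polynomial $F$. We are interested in the degenerate case
\begin{equation}\label{cusp}
F(\rho)=-(\rho-1)^k+O\big((\rho-1)^{k+1}\big),\qquad k\geq3\text{ odd}.
\end{equation}
The standard example, with $k=3$, is Schl\"ogl's model $\emptyset\rightleftharpoons A$, $2A\rightleftharpoons3A$ \cite{Sch72}. Its critical behaviour has long been predicted to be that of a $\Phi^4$ theory \cite{BT81}.

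We place the system in a random environment. The rate of immigration $\emptyset\to A$ is perturbed by $\ve^{\gamma+\alpha}\zeta$, where $\alpha<0$ and $\zeta$ is a smooth field with space-time correlations of order $|z|^{2\alpha-4}$ in the parabolic distance. We rescale diffusively, measure the deviation of the density from one in units of $\ve^\gamma$, and take $\lambda=\ve^{2-(k-1)\gamma}$. The formal limit is
\begin{equation}\label{limit}
(\partial_t-\Delta)\Phi=-\Phi^k+\xi ,
\end{equation}
where $\xi$ is the scaling limit of $\zeta$. The solution is a distribution of regularity just below $\alpha$. The equation is subcritical in the sense of \cite{Hai14} when $\alpha>-2/(k-1)$, and the number of divergent terms in its renormalisation grows without bound as $\alpha$ approaches this value.

Gabriel and Tempelmayr \cite{GT26} showed that \eqref{limit} is universal among weakly nonlinear reaction-diffusion \emph{equations} with long-range noise. Their result covers the full subcritical regime and concerns the model in the sense of regularity structures. Behind such results lies the question of whether \eqref{limit} describes systems made of individual particles. In informal terms, our answer is the following.

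\medskip\noindent\textbf{Theorem.} \textit{Let $d\geq4$, or $d=3$ and $k\geq5$, and let $\alpha\in(-\frac2{k-1},0)$. For every reaction scheme satisfying \eqref{cusp}, the rate constants and the initial density can be adjusted by $o(1)$ so that the rescaled density field converges in probability, at a polynomial rate, to the renormalised solution of \eqref{limit}. The limit does not depend on the reaction scheme.}
\medskip

The precise statement is Theorem~\ref{main}. We point out three features.
\begin{itemize}
\item For $k=3$ and $d=4$ the theorem covers all $\alpha\in(-1,0)$. In the notation of \cite{GT26}, these are the exponents of the $\Phi^4_{4-2s}$ models for all $s\in(0,1)$.
\item In microscopic units, the density, the reaction range and the scale on which $\zeta$ varies are all of order one. The particles' own fluctuations disappear from the limit, but they enter the choice of rates to an order that diverges at criticality.
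\item The system starts from a Poisson configuration, far from equilibrium, and the approximation holds up to macroscopic times $\ve^{-c}$. The proof also constructs the solution of \eqref{limit} from zero initial data, globally in time.
\end{itemize}

Weak universality for $\Phi^4$-type equations was established for SPDEs in \cite{HX18,FG19}. Duch \cite{Duc25} treated polynomial SPDEs with short-range noise in the full subcritical regime, locally in time and for data close to equilibrium. The general solution theory \cite{BCCH21} has a similar restriction on the data, and global a priori bounds were proved in \cite{CMW23}.

On the side of particle systems, the Ising--Kac model and its relatives converge to dynamical $\Phi^{2n}_d$ models in dimensions one \cite{BPRS93,FR95}, two \cite{MW17,SW18,Ibe17} and three \cite{GMW}. There the interaction range diverges, and a fixed finite list of divergent terms is treated. For the short-range reaction-diffusion models of \cite{DFL86}, the critical magnetisation in one dimension was studied in \cite{DL25,CLT26}. We know of no earlier derivation of a singular SPDE from a particle system throughout a subcritical regime.

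Our result has limitations. The environment may be non-Gaussian, but it has the particular form of Assumption~\ref{env}, which is more restrictive than the spectral gap hypothesis of \cite{GT26}. The environment dominates the particles' own noise, so we do not address the white-noise problem posed in \cite{CLT26}. For $d=k=3$ we only reach $\alpha>-\frac14$. Finally, the limit is identified as the limit of renormalised smooth solutions, and convergence is stated at fixed times.

We expand conditional moments in the representation of Doi and Peliti \cite{Doi76,Pel85}. We bound the expansion with Polchinski's equation \cite{Pol84}, in the spirit of \cite{Kup16,Duc25}. As in the correlation function method of De Masi and Presutti \cite{DP91}, the expansion is used for a short time and then restarted from the current configuration.

The difficulty is that, near criticality, restarting creates many relevant terms at the initial time. They can be very large individually, and only their sum can be controlled along the evolution. We therefore move these terms to order zero at every dyadic scale, and prove that the truncated expansion hardly depends on how this is done. This \emph{regrading} is the main new ingredient. Two further devices are borrowed. We compare with the SPDE through a feedback forcing, as in data assimilation \cite{AOT14}. We then remove the forcing using the fact that ordered random variables with close laws are close, as in work on synchronisation by noise \cite{FGS17}.

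\subsection*{Outline}
Section~\ref{sec:main} states the assumptions and the main result, and reduces it to a tracking estimate. Section~\ref{sec:alg} sets up the expansion. The counterterms are chosen in Section~\ref{sec:bulk}, and Section~\ref{sec:bdry} develops the regrading. Section~\ref{sec:prop} propagates the resulting bounds along the true evolution.

\section{Assumptions and main result}\label{sec:main}

From now on we use macroscopic units. We write $\TT=\RR^d/\mathbf Z^d$, $D=d+2$ and $z=(t,x)$, and use the parabolic distance. We denote by $G_t$ both the heat semigroup and its kernel. The parameter $\ve$ ranges over negative powers of $2$.

\subsection{Assumptions on the reactions and the environment}

\begin{assumption}[Exponents]\label{exp}
The integer $k\geq3$ is odd, $\alpha<0$, and
\[
\frac{2-\alpha}k<\gamma<\min\Big\{\frac2{k-1},\frac d{k+1}\Big\}.
\]
We set $a=2-(k-1)\gamma$, $\lambda=\ve^a$ and $\delta=\ve^\gamma$.
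\end{assumption}

The lower bound is equivalent to $\gamma+\alpha>a$, so the environment is a small perturbation of the immigration rate. The two upper bounds say that $a>0$ and that the particles' own noise is negligible on large scales. If $d\geq4$, or $d=3$ and $k\geq5$, such a $\gamma$ exists for every $\alpha\in(-\frac2{k-1},0)$. In all cases $\gamma<1$, $d\geq3$ and $\alpha+\frac d2>1$.

\begin{assumption}[Reactions]\label{reac}
There are finitely many reactions $\iota$, each of a type $p_\iota\to q_\iota$ and with a rate constant $\beta_\iota>0$. Reaction $\iota$ comes with a bounded, compactly supported probability density $J_\iota$ on $(\RR^d)^{p_\iota}$ and a probability kernel $\pi_\iota(x;dy')$ from $(\RR^d)^{p_\iota}$ to a bounded subset of $(\RR^d)^{q_\iota}$. Both are invariant under changing the sign of all positions. Reaction $0$ is of type $0\to1$. The polynomial $F(\rho)=\sum_\iota\beta_\iota(q_\iota-p_\iota)\rho^{p_\iota}$ satisfies \eqref{cusp}.
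\end{assumption}

The kernel $\pi_\iota$ may have atoms, so reactants may survive in place. One admissible scheme consists of the reactions $p\to p+(-1)^p$, $0\leq p\leq k$, with rate constants $\binom kp$.

\begin{assumption}[Environment]\label{env}
Let $\mathcal K\geq0$ be smooth, even in $x$, supported in $(0,1)\times\{|x|<\frac14\}$ and of integral one. Let $H\colon\RR\to\RR$ be smooth and odd, with bounded derivatives of all positive orders. For dyadic $r\leq1$, let $W_r,W_r'$ be independent white noises on $(0,\infty)\times\TT$. Set
\[
Y_r(z)=r^{-D/2}\int\mathcal K\Big(\frac{t-t'}{r^2},\frac{x-x'}r\Big)W_r(dz'),
\]
define $Y_r'$ in the same way from $W'_r$, and put
\[
X_r=r^\alpha\big(Y_r+H(Y_r')\big),\qquad X^\ve=\sum_{\ve\leq r\leq1}X_r,\qquad \xi_\ve=(\partial_t-\Delta)X^\ve .
\]
\end{assumption}

The microscopic field $\zeta(t,x)=\ve^{2-\alpha}\xi_\ve(\ve^2t,\ve x)$ is smooth and of order one, and its covariance is $O(|z|^{2\alpha-4})$. This is the decay $|z|^{2s-D}$ of \cite{GT26}, with $s=\alpha+\frac D2-2$. For nonlinear $H$ the noise is non-Gaussian on every scale.

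\subsection{Setup and main result}

Given the environment and rate constants $\beta^\ve_\iota>0$, the point configuration $\eta_t$ on $\TT$ evolves as follows. Each particle moves with generator $\Delta$. Each ordered tuple of distinct particles $x_1,\dots,x_{p_\iota}$ reacts around $y\in\TT$ at rate
\[
\lambda\ve^{-D}\beta^\ve_\iota\,J_\iota\big((x-y)/\ve\big)\,dy .
\]
It is then replaced by particles at $y+\ve y'_i$, where $y'$ has law $\pi_\iota((x-y)/\ve;\cdot)$. For $\iota=0$ this rule is modified: particles immigrate with space-time intensity $(\lambda\ve^{-D}\beta_0^\ve+\ve^{-d}\delta\,\xi_\ve)_+$. The fluctuation field is
\[
\varphi^\ve_t=\delta^{-1}(\ve^d\eta_t-1).
\]
We compare it with the classical solution of
\begin{equation}\label{spde}
(\partial_t-\Delta)\Phi_\ve=F_\ve(\Phi_\ve)+\xi_\ve,\qquad\Phi_\ve(0)=0,\qquad F_\ve(y)=-y^k+\sum_{j<k\text{ odd}}C_{j,\ve}\,y^j .
\end{equation}
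The counterterms $C_{j,\ve}$ are fixed by the usual renormalisation conditions of the flow equation, stated in \eqref{rc}. These prescribe arbitrary values $\mu_j\in\RR$, for odd $j<k$, for the effective coefficients at unit scale. They do not involve the reaction scheme.

\begin{theorem}\label{main}
Let Assumptions~\ref{exp}--\ref{env} hold, and fix the numbers $\mu_j$.
\begin{enumerate}
\item For every $t>0$, $\Phi_\ve(t)$ converges almost surely in $H^{-D}(\TT)$ to a limit $\Phi(t)$.
\item There are $c>0$ and deterministic $\beta^\ve_\iota\to\beta_\iota$ and $\rho_\ve\to1$ with the following property. Let $\eta_0$ be Poisson with intensity $\rho_\ve\ve^{-d}$, independent of the environment. Then for small $\ve$ and every $t\in[\ve^c,\ve^{-c}]$, with probability at least $1-\ve^c$, the system does not explode before time $t$ and
\[
\|\varphi^\ve_t-\Phi(t)\|_{H^{-D}}\leq\ve^c .
\]
\end{enumerate}
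\end{theorem}

\subsection{Outline of the proof of the main result}

Let $j_0=\max_\iota p_\iota$. We fix $\kappa>0$, sufficiently small in terms of $d,k,\alpha,\gamma$ and $j_0$. Let $\ell_i=2^i\ve$, let $\ell_*=\ell_I$ be the smallest of these scales that is at least $\ve^{\kappa^2}$, and let $T=1/\ell_*$. The rest of the paper proves the following estimate.

\begin{proposition}[Tracking]\label{track}
There are $\beta_\iota^\ve\to\beta_\iota$ and $\rho_\ve\to1$ such that the following holds for both $\ve'=\ve$ and $\ve'=2\ve$. There is a random function $f$ with $|f|\leq\ve^{\kappa/2}$, vanishing for $t\leq\ell_*^2$, such that the solution of
\begin{equation}\label{forced}
(\partial_t-\Delta)\Psi=F_{\ve'}(\Psi)+\xi_{\ve'}+f,\qquad\Psi(0)=0,
\end{equation}
has this property. For each $t\in[\ell_*^2,T]$, with probability at least $1-\ell_*$, there is no explosion before $t$ and
\[
\|\varphi^\ve_t-\Psi_t\|_{H^{-D}}\leq\ve^{\kappa/2},\qquad\Big|\int_\TT\Psi_t\Big|\leq\ell_*^{-2}.
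\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Shift $W_{\ell_*}$ by $\pm\ve^{\kappa/2}\ell_*^{-\alpha-D/2}t$ on $[0,T]$, and let $\Phi^\pm$ be the resulting solutions of \eqref{spde} with cutoff $\ve'$. Since $\mathcal K\geq0$, the shift changes $\xi_{\ve'}$ by $\pm h(t)$, where $h\geq0$ and $h=\ve^{\kappa/2}$ for $t\geq\ell_*^2$. By the comparison principle, both $\Psi$ and $\Phi_{\ve'}$ lie between $\Phi^-$ and $\Phi^+$.

By the Cameron--Martin theorem, the laws of $\Phi^+$ and $\Phi^-$ on $[0,T]$ are within $\ve^{\kappa/2}\ell_*^{-C}\leq\ve^{\kappa/3}$ in total variation. Let $\chi_0$ be the projection of $\RR$ onto $[-2\ell_*^{-2},2\ell_*^{-2}]$. The variable $\chi_0(\int\Phi^+_t)-\chi_0(\int\Phi^-_t)$ is non-negative and has expectation at most $\ve^{\kappa/4}$. It therefore exceeds $\ve^{\kappa/8}$ with probability at most $\ve^{\kappa/8}$. If it does not, and $|\int\Psi_t|\leq\ell_*^{-2}$, then $\chi_0$ acts as the identity on both integrals. In that case
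\[
\|\Psi_t-\Phi_{\ve'}(t)\|_{L^1}\leq\int_\TT(\Phi_t^+-\Phi_t^-)\leq\ve^{\kappa/8}.
\]
Hence, outside an event of probability $2\ell_*$, the field $\varphi_t^\ve$ is within $\ve^{\kappa/9}$ of $\Phi_{\ve'}(t)$ in $H^{-D}$. Using this for both values of $\ve'$ bounds $\Phi_\ve(t)-\Phi_{2\ve}(t)$. Summing over dyadic $\ve$ and applying the Borel--Cantelli lemma gives both claims.
\end{proof}

The proof of Proposition~\ref{track} has three parts.
\begin{itemize}
\item \emph{Bulk vertices.} We bound the translation-invariant part of the expansion, to all orders and for both systems at once. This determines the rates and the counterterms (Proposition~\ref{bulk}).
\item \emph{Boundary vertices.} We extend the bounds to expansions started from one state. They hold as long as a single resummed field is bounded at each scale (Proposition~\ref{bdry} and Lemma~\ref{canon}).
\item \emph{Propagation.} The truncated expansion is almost a martingale (Lemma~\ref{conc}). The resummed field stays bounded, by diffusion below the scale $\ell_*$, and by damping and feedback at that scale.
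\end{itemize}

\paragraph{Conventions.} We write $A\lesssim B$ if $A\leq C|\log\ve|^CB$. Here $C$ may depend on orders of expansion and numbers of legs, but not on $\ve$, the scale or the state. Any positive power of $\ell_*$ beats such a factor. Exponents written as $\ve^{-C}$ never depend on the truncation order $K$ or the moment $p$ introduced below. We use the notation
\[
\bar a=a-j_0\kappa,\qquad \fs(\ell)=\ell^{-\gamma-\kappa},\qquad\theta(\ell)=(\ve/\ell)^\kappa,\qquad\nu(\ell)=\ell^{\gamma+\alpha}+\theta(\ell).
\]
The function $\fs$ will bound the field at scale $\ell$, and $\fs\theta$ will bound the difference of the two systems.

\section{Algebraic framework}\label{sec:alg}

\subsection{Polynomials and observables}

Let $P$ be a polynomial functional of a function $\varphi$ on $\TT$, with bounded Borel kernels. Write it in terms of $\rho=1+\delta\varphi$. Then replace $\rho^{\otimes j}$ by $\ve^{dj}$ times the sum of Dirac masses at ordered $j$-tuples of distinct particles. This defines an observable $\cW P(\eta)$, whose expectation under the Poisson law of intensity $\ve^{-d}\rho$ is $P(\varphi)$. With $\hat\psi=\ve^d\psi/\delta$, we have
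\begin{equation}\label{wick}
\cW e^{\la\psi,\varphi\ra}(\eta)=e^{-\la\psi,1\ra/\delta}\prod_{x\in\eta}\big(1+\hat\psi(x)\big).
\end{equation}
Here and below, identities between exponentials are identities between Taylor coefficients. Applying the generator $\cL$ to \eqref{wick}, we find that, while the positive part in the immigration rate is inactive,
\[
\cL\,\cW P=\cW\big[\la\Delta\varphi+\xi_\ve,\partial_\varphi\ra P+V(\partial_\varphi,\varphi)P\big].
\]
The derivatives act on $P$ only, the Laplacian is understood in the mild sense, and
\begin{multline}\label{bare}
V(\psi,\varphi)=\lambda\ve^{-D}\sum_\iota\beta^\ve_\iota\int dy\int J_\iota(x)\,dx\prod_i\big(1+\delta\varphi(y+\ve x_i)\big)\\
\times\Big[\int\pi_\iota(x;dy')\prod_i\big(1+\hat\psi(y+\ve y_i')\big)-\prod_i\big(1+\hat\psi(y+\ve x_i)\big)\Big].
\end{multline}
We call the arguments of a monomial its \emph{legs}. Every term of $V$ has at least one $\psi$-leg. The term with $l$ $\psi$-legs and $j$ $\varphi$-legs has total variation $\lesssim\ve^{a-d_{l,j}}$ per unit volume, where
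\[
d_{l,j}=D-l(d-\gamma)-j\gamma .
\]
For $l=1$, its total mass per unit volume is $\ve^{a-d_{1,j}}\sum_\iota\beta_\iota^\ve(q_\iota-p_\iota)\binom{p_\iota}j$. Note that $d_{1,j}=2-(j-1)\gamma$ and $d_{1,k}=a$. By Assumption~\ref{exp}, $d_{2,0}<a$.

\subsection{Effective vertices and formal expectations}

Let $\Psi$ solve \eqref{forced}, and set $v_1=\varphi^\ve-X^\ve$ and $v_2=\Psi-X^{\ve'}$. In these variables $\xi$ disappears, and the nonlinear terms are evaluated at $v_1+X^\ve$ and $v_2+X^{\ve'}$. The rates and counterterms will be finite sums $\beta^\ve=\sum_{n\geq1}\beta^{(n)}$ and $F_{\ve'}=\sum_{n\geq1}F^n$. The index $n$ is the \emph{order}, which we track with a formal variable $\omega$. Let $V^n$ be \eqref{bare} with the rates $\beta^{(n)}$.

The \emph{state} at time $u$ consists of $\eta_u$, $v_2(u)$ and the white noises up to time $u$. When we discuss a single state, we reset the clock so that $u=0$. Given the past, each $X_r$ is a smooth field with dependence range of order $r$, and it has the stationary law for $t\geq r^2$. We call a state \emph{tame} if
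\begin{itemize}
\item every ball of radius $\ve$ contains $\lesssim\ve^{-\kappa}$ particles, and $\|v_2\|_\infty\lesssim\ve^{-\gamma}$;
\item the conditional means of $Y_r$ and $Y'_r$ are $\lesssim1$, and each of their first few derivatives costs a factor $1/r$ per unit of parabolic degree.
\end{itemize}
For a tame state, the $q$-th conditional cumulant of $X_r$ is $\lesssim r^{q\alpha}$ and is smooth at scale $r$.

For $\psi=(\psi_1,\psi_2)$ and $\varphi=(\varphi_1,\varphi_2)$ defined on space-time, put
\begin{align*}
\mathbf V(\psi,\varphi)&=\sum_{n\geq1}\omega^n\int_0^\infty\big[V^n(\psi_1,\varphi_1)+\la\psi_2,F^n(\varphi_2)\ra\big]\,dt,\\
\mathbf I(\psi)&=\log\cW e^{\la\psi_1(0),\cdot\ra}(\eta)-\la\psi_1(0),X^\ve(0)\ra+\la\psi_2(0),v_2\ra .
\end{align*}
The terms of $\mathbf I$ have order zero and no $\varphi$-legs.

Fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\ell\geq\ve$ let
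\[
\Gamma_\ell(t,x)=1_{t>0}\,\chi(t/\ell^2)\,\chi\Big(\frac{|x|^2}{|\log\ve|^2(t+\ve^2)}\Big)G_t(x).
\]
The kernel $\dot\Gamma_\ell=\ell\partial_\ell\Gamma_\ell$ is $\lesssim\ell^{-d}$, is smooth at scale $\ell$, and is supported in $\{\ell^2\leq t\leq2\ell^2,\ |x|\lesssim\ell\}$. The spatial cutoff changes $G_t$ by $O(\ve^\infty)$ in $L^1$. By the integration used in Lemma~\ref{first} below, it changes each coefficient of our expansions by $O(\ve^\infty)$. We ignore such errors.

The \emph{effective vertices} $U_\ell$ are defined by
\begin{equation}\label{eff}
e^{U_\ell(\psi,\varphi)}=\EE\Big[e^{\la\partial_\varphi,\Gamma_\ell*\partial_\psi\ra}\,e^{\mathbf V(\psi,\varphi+X^{\leq\ell})+\mathbf I(\psi)}\,\Big|\,\text{state}\Big].
\end{equation}
Here $X^{\leq\ell}$ is the part of $(X^\ve,X^{\ve'})$ with $r\leq\ell$, and $X^{>\ell}$ denotes the rest. Thus $U_\ell$ is a sum over connected graphs. A line $\Gamma_\ell$ joins a $\psi$-leg to a later $\varphi$-leg, and a cumulant of $X^{\leq\ell}$ joins several $\varphi$-legs.

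Let $U^n_{l,j}$ be the kernel of order $n$ with $l$ $\psi$-legs and $j$ $\varphi$-legs. It is a measure supported on configurations of diameter $\lesssim\ell$. It vanishes unless $j\leq nj_0$. It also vanishes unless $l\geq1$, because the $\psi$-legs of the latest vertex cannot be joined to anything. Kernels with $(l,j)=(1,0)$ are called \emph{sources}.

Let $h\leq\ell^2$, let $g$ be a test function with two components, and put $\psi_{h,g}(t)=1_{t\leq h}G_{h-t}g$. The \emph{formal expectation} $\FE$ of polynomials in $(v_1,v_2)$ at time $h$ is defined by
\begin{equation}\label{formal}
\log\FE\,e^{\la g,(v_1,v_2)(h)\ra}=U_\ell\big(\psi_{h,g},\,X^{>\ell}+G*\mathbf f\big)+\la\psi_{h,g},\mathbf f\ra,\qquad\mathbf f=(0,1_{t>0}f),
\end{equation}
where $f$ is regarded as a given function. By \eqref{wick} and Wick's theorem, $\FE P$ is the Duhamel series in $\omega$ for the expectation of $\cW P$ at time $h$, conditional on the state and on $X^{>\ell}$. We use the words \emph{formal mean} for the first moment, summed over the orders $n\leq K$. The integer $K$ is chosen at the very end.

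We change variables to $v=v_1$ and $w=v_2-v_1$, with the dual change of variables for $\psi$. Every leg now has type $v$ or $w$. Lines preserve types, and $X_r$ with $r\geq2\ve$ only attaches to legs of type $v$. For each kernel, let $e$ be the positive part of the number of $\psi$-legs of type $w$ minus the number of $\varphi$-legs of type $w$. We suppress the types in the notation.

Between dyadic scales, \eqref{eff} gives Polchinski's equation
\begin{equation}\label{flow}
\ell\partial_\ell U=\la\partial_\varphi,\dot\Gamma_\ell*\partial_\psi\ra U+\la\partial_\varphi U,\dot\Gamma_\ell*\partial_\psi U\ra .
\end{equation}
At a dyadic scale $\ell\geq2\ve$, $U$ jumps to $\log\EE\exp U(\psi,\varphi+X_\ell)$. We call both the right-hand side of \eqref{flow} and the jumps \emph{increments}, and integrals over scales include the jumps. The system is triangular. An increment of $U^n_{l,j}$ involves only kernels of order less than $n$ and kernels of order $n$ with more than $j$ $\varphi$-legs. All inductions below run upwards in $n$ and downwards in $j$.

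\subsection{Norms}

A function is \emph{$\ell$-smooth} in a set of space-time variables if it is bounded by $1$ and its mixed derivatives are bounded by $\ell^{-(\text{parabolic degree})}$. We allow up to one time derivative and two space derivatives in each of these variables. For a kernel $U$ with $(l,j)$ legs, set
\[
\|U\|_\ell=\ell^{\,l(\gamma-d)-j\gamma}\sup_\phi|U(\phi)| .
\]
The supremum runs over Borel functions $\phi$ that are $\ell$-smooth in the $\varphi$-legs and vanish unless the first $\psi$-leg lies in some parabolic box of size $\ell$. For sources we also use the \emph{weak norm}, in which $\phi$ must be $\ell$-smooth in the $\psi$-leg. Let $L_j(\phi)=\int_{t>0}\phi(z;z,\dots,z)\,dz$ be the local kernel with $(1,j)$ legs, so that $\|L_j\|_\ell\simeq\ell^{d_{1,j}}$.

\begin{lemma}\label{rules}
Let $r\leq\ell$, and consider kernels of diameter $\lesssim r$.
\begin{enumerate}
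\item[(a)] Joining two legs by $\dot\Gamma_r$, within one kernel or between two, gives a kernel whose norm at scale $r$ is $\lesssim$ the product of the norms involved. For a source the weak norm suffices. The same holds for attaching $q$ $\varphi$-legs to a cumulant of $X_r$, with an extra factor $r^{q(\gamma+\alpha)}$.
\item[(b)] We have $\|U\|_\ell\lesssim(\ell/r)^{d_{l,j}}\|U\|_r$. If $U$ is supported at times $|t|\lesssim r^2$, the exponent improves to $d_{l,j}-2$.
\item[(c)] Let $l=1$. Suppose that, outside $\{t\lesssim r^2\}$, $U$ agrees with a kernel $\bar U$ that is invariant under translations and spatial reflection and has mass $c$ per unit volume. Then
\[
\|U-cL_j\|_\ell\lesssim(\ell/r)^{(1-j)\gamma}\big(\|U\|_r+\|\bar U\|_r\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), absorb the line or the cumulant into the test function, and apply the kernels one after the other. The size $r^{-d}$ of $\dot\Gamma_r$ matches the normalisation $r^{\gamma-d}r^{-\gamma}$ of the two legs it removes. For (b), cover a box of size $\ell$ by $(\ell/r)^D$ boxes of size $r$. Only $\lesssim(\ell/r)^d$ of them meet the initial layer.

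For (c), note that $(1-j)\gamma=d_{1,j}-2$, and treat the boxes in the initial layer as in (b). On the other boxes, expand $\phi$ to first order in the spatial variables of the $\varphi$-legs, around the position of the $\psi$-leg. The constant term gives $cL_j(\phi)$, and the linear term vanishes by reflection. On the support of $\bar U$, the remainder is $\lesssim(r/\ell)^2$ times an $r$-smooth function.
\end{proof}

We write $\bar U_\ell$ for the \emph{bulk} vertices. They are defined by \eqref{eff} on $\RR^{1+d}$, with $\mathbf I=0$, with the interaction present at all times, and with the stationary environment. For $\ell\lesssim\ell_*$, the kernels of $U_\ell$ and their increments agree with the bulk ones outside $\{t\lesssim\ell^2\}$.

\begin{lemma}[First step]\label{first}
Suppose that $|\beta^{(n)}|\lesssim\lambda^{n-1}$ and that the $j$-th coefficient of $F^n$ is $\lesssim\ve^{na-d_{1,j}}$. Then $\|\bar U^n_{l,j}\|_\ve\lesssim\ve^{na}$ at scale $\ve$. For tame states, $\|U^n_{l,j}\|_\ve\lesssim\ve^{n\bar a+\kappa(j-1)}$ at scale $\ve$. Both bounds hold in total variation.
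\end{lemma}

\begin{proof}
Rescale so that $\ve$ becomes the unit of length. A vertex of order $n$ then carries a factor $\ve^{na}$, the cumulants of the environment are $\lesssim1$, and each term of $\mathbf I$ has local mass $\lesssim\ve^{-\kappa}$. All points of a graph lie in a region of size $\lesssim1$.

Lines never join the two systems, so we may integrate them separately. A vertex of the particle system has a bounded density in its $\varphi$-legs, and given these, its $\psi$-legs have bounded mass. We integrate these vertices from the latest to the earliest, using $\sup_t\|\Gamma_\ve(t)\|_{L^1}\leq1$. The vertices of the second system form trees with bounded inputs, which we integrate from the earliest to the latest. Each integration costs $\lesssim1$. For $n\geq1$, a graph contains at most $nj_0-j$ terms of $\mathbf I$, which gives the stated power.
\end{proof}

\section{Bulk vertices}\label{sec:bulk}

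For each of the two systems separately, let $c^n_j(\ell)$ be the mass per unit volume of its bulk kernel of order $n$ with $(1,j)$ legs. We call $(n,j)$ \emph{tuned} if $n\geq1$ and $na\leq d_{1,j}$. There are finitely many tuned pairs. All have $j\leq k$, and $j=k$ only occurs with $n=1$. On both systems we impose
\begin{equation}\label{rc}
c^1_k(1)=-1,\qquad c^1_j(1)=\mu_j\ \ (j<k\text{ odd}),\qquad c^n_j(1)=0\ \text{ for all other tuned pairs}.
\end{equation}
These conditions are imposed without the spatial cutoff in $\Gamma_1$. Hence $F_{\ve'}$ depends on $\ve'$ but not on $\ve$.

\begin{proposition}[Choice of counterterms]\label{bulk}
There are $\beta^{(n)}$ and odd polynomials $F^n$, vanishing for large $n$, that satisfy \eqref{rc} and the hypothesis of Lemma~\ref{first}. They can be chosen so that $\beta^{(1)}\to\beta$ and $F_{\ve'}$ has the form \eqref{spde}. For $\ve\leq\ell\leq1$, all bulk kernels and their increments satisfy
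\begin{equation}\label{bulkbound}
\|\bar U^n_{l,j}\|_\ell\lesssim\ell^{na}\theta(\ell)^e .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1 \textnormal{(bounds)}.} Suppose first that the counterterms are given. We argue by induction. The weights in \eqref{bulkbound} are submultiplicative, so the increments obey \eqref{bulkbound} by Lemma~\ref{rules}(a). It remains to integrate them, starting from Lemma~\ref{first}.

If $l\geq2$, then $na-\kappa l-d_{l,j}>0$, because $d_{2,0}<a$ and $\kappa$ is small. We integrate upwards from $\ve$ using Lemma~\ref{rules}(b).

If $l=1$, we split off the local part. For $j=0$ nothing else remains. For $j\geq1$, the remainder is integrated upwards by Lemma~\ref{rules}(c), since $na-\kappa>(1-j)\gamma$. The increment of the local coefficient at scale $r$ is $\lesssim r^{na-d_{1,j}}\theta(r)^e$. If $(n,j)$ is not tuned, this is a positive power of $r$, and we integrate upwards from $\ve$. If it is tuned, we integrate downwards from $\ell=1$. When $e=0$, the coefficient at $\ell=1$ is bounded by \eqref{rc}. When $e=1$, it is the difference of the coefficients of the two systems, which vanishes by \eqref{rc}. This proves \eqref{bulkbound}.

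\textbf{Step 2 \textnormal{(existence)}.} Suppose that the orders below $n$ have been chosen. At order $n$, give both systems a provisional local counterterm $\sum_jx_jL_j$, where $j$ runs over the tuned values and each system has its own coefficients. For $n=1$ this is added to the rates $\beta$ and to $-y^k$, respectively. At its own order, such a counterterm is only attached to the environment. Conditions \eqref{rc} therefore determine the $x_j$ successively, from the largest $j$ downwards. The downward integration in Step~1 shows that $|x_j|\lesssim\ve^{na-d_{1,j}}$.

For $n=1$ we can say more. Attaching a leg to $X^\ve$ gains a factor $\ve^{\gamma+\alpha}$, so \eqref{cusp} gives $x_j=o(\ve^{a-d_{1,j}})$ for the particle system. For the second system $x_k=0$, and $x_j=0$ for even $j$ at every order by symmetry. This defines $F^n$.

For the particle system we trade the local counterterm for a change of rates. By \eqref{cusp} and Descartes' rule of signs, $F$ has at least $k+1$ monomials. So there are $k+1$ reactions with distinct $p_\iota$ and with $q_\iota\neq p_\iota$. Their rates at order $n$ enter $(\ve^{d_{1,j}-a}c^n_j(1))_{j\leq k}$ linearly, through the matrix
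\[
\Big((q_\iota-p_\iota)\tbinom{p_\iota}j\Big)_{j,\iota}+o(1).
\]
This matrix is invertible, by the Vandermonde determinant. Hence a change of rates of size $\lesssim\lambda^{n-1}$, and of size $o(1)$ if $n=1$, has the same effect on \eqref{rc} as the local counterterm. Step~1 now applies at order $n$.
\end{proof}

We record the form of the first order. For the second system, the first-order bulk vertex at scale $\ell$ is a local polynomial. Its average over shifts by $X^{>\ell}$ is $-y^k+\sum_j\mu_jy^j$. It is thus a combination of Appell polynomials, as in \cite{GT26}, and has the form
\begin{equation}\label{appell}
-y^k+\sum_{j<k}c^1_j(\ell)\,y^j,\qquad|c^1_j(\ell)|\lesssim\ell^{(k-j)\alpha}.
\end{equation}
By the case $e=1$ of \eqref{bulkbound}, the first-order kernels of the particle system agree with \eqref{appell} up to $\lesssim\ell^a\theta(\ell)$ in norm.

\section{Boundary vertices}\label{sec:bdry}

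We now start the expansion from a tame state, and consider scales $\ell\lesssim\ell_*$. The expected size of $U^n_{l,j}$ is
\[
N^n_{l,j}(\ell)=\ell^{\,n\bar a+\kappa(j-1)}\,\theta(\ell)^e\,\nu(\ell)^{\,l\,1_{l\geq2}} .
\]
Lemma~\ref{rules} fails to propagate this bound for the sources of order at most $n_0=\lfloor(\gamma+2\kappa)/\bar a\rfloor$, and $n_0$ diverges at criticality. We therefore allow ourselves to move sources from one order to another.

\subsection{Regradings}

\begin{definition}
A \emph{regrading} is a family $R=(R_i)_{i\geq1}$ of polynomials in $\omega$ of degree at most $n_0$, with $R_i=0$ at $\omega=1$. The coefficients of $R_i$ are sources supported in $\{|t|\lesssim\ell_i^2\}$, of total mass $\lesssim\ve^{-C}$. The regraded vertices are obtained by adding $R_i$ to $U$ at the scale $\ell_i$, after the jump, and then continuing the flow. A regrading is \emph{admissible} for a tame state up to scale $\ell$ if, at all scales $r\leq\ell$, the regraded sources of order $n\leq n_0$ have weak norm $\lesssim N^n_{1,0}(r)$.
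\end{definition}

We keep the notation $U_\ell$ for the regraded vertices, and use them in \eqref{formal}. The $R_i$ do not count as increments. Adding $R_i$ has two effects on $U_\ell$. It adds the linear term $\la\psi,R_i\ra$, and it shifts all $\varphi$-legs by $(\Gamma_\ell-\Gamma_{\ell_i})*R_i$.

\begin{proposition}\label{bdry}
Let $R$ be admissible up to scale $\ell$. Then at all scales up to $\ell$, all increments are $\lesssim N^n_{l,j}$, and so are all kernels other than the sources of order at most $n_0$. For the bounds at order $n$, admissibility is needed only at orders less than $n$.
\end{proposition}

\begin{proof}
The weights $N$ are submultiplicative under \eqref{flow}. They are also submultiplicative under the jumps. Indeed, when the environment joins several kernels, each of them gains a factor $r^{\gamma+\alpha}\leq\nu(r)$. Lemma~\ref{rules}(a) thus bounds the increments inductively. We integrate them upwards from the bound of Lemma~\ref{first}, which is $\lesssim N(\ve)$. There are three cases.

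If $n=0$ and $l\geq2$, the kernel is a term of $\mathbf I$ and does not change with the scale. It is supported at $t=0$, and $2-d_{l,0}=l(d-\gamma)-d\geq(2l+1)\kappa$. So Lemma~\ref{rules}(b) applies.

If $n\geq1$ and $l\geq2$, then $n\bar a-(2l+1)\kappa>d_{l,j}$, and Lemma~\ref{rules}(b) applies again.

If $l=1$, we subtract the local part of the bulk kernel. By \eqref{bulkbound} its norm is $\lesssim\ell^{na}\theta^e\leq N^n_{1,j}$. The remainder is integrated by Lemma~\ref{rules}(c), which requires
\[
n\bar a+\kappa(j-2)>(1-j)\gamma .
\]
This holds if $n,j\geq1$, and also if $j=0$ and $n>n_0$.
\end{proof}

The sources of low order always satisfy the crude bound $\|U^n_{1,0}\|_\ell\lesssim\ve^{-C}$, by Lemma~\ref{rules}(b). The next two lemmas allow us to keep a regrading fixed for a short time and then replace it.

\begin{lemma}[Robustness]\label{robust}
There is a constant $C_1$ such that an admissible regrading remains admissible, with larger implicit constants, under the following changes.
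\begin{enumerate}
\item A bounded number of particles is added or removed.
\item The particle positions, the absolutely continuous parts of $v_1$ and $v_2$, the conditional means of $Y_r$ and $Y_r'$ with their derivatives, and the time origin of $R$ are each perturbed by at most $\ve^{C_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both changes preserve tameness. For the first, we use induction on $n\leq n_0$. By Proposition~\ref{bdry}, the increments of $U^n_{1,0}$ at scale $r$ are $\lesssim N^n_{1,0}(r)$ for both states. Since $R$ is fixed, they differ only within distance $\lesssim r$ of the modified particles. The same is true of the kernels at scale $\ve$. Such a localised difference involves $\lesssim1$ boxes of size $r$. It therefore contributes $\lesssim(r/\ell)^{d-\gamma}N^n_{1,0}(r)$ at scale $\ell$, and these contributions sum to $\lesssim N^n_{1,0}(\ell)$.

For the second change, the sources of order at most $n_0$ are sums of finitely many graphs, each of size $\lesssim\ve^{-C}$. When tested against $\ell$-smooth functions, they are H\"older continuous in the listed data with constant $\lesssim\ve^{-C}$. For the particle positions this follows from $\|G_t(\cdot-x)-G_t\|_{L^1}\lesssim\min\{1,|x|/\sqrt t\}$.
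\end{proof}

\begin{lemma}[Independence of the regrading]\label{indep}
Let $K\geq n_0$, and let $R$ and $R'$ be admissible for the same state up to scale $\ell$. Then the corresponding kernels satisfy
\[
\Big\|\sum_{n\leq K}\big(U^n_{l,j}-U'^{\,n}_{l,j}\big)\Big\|_\ell\lesssim\ve^{-C}\ell_*^{K\bar a}.
\]
\end{lemma}

\begin{proof}
In this proof, multiply the norm at scale $r$ by $r^{-\kappa(j-1)}$. Lemma~\ref{rules}(a) still holds. Kernels of order $n$ then have size $\lesssim\ell_*^{n\bar a}$, where low-order sources are measured in the weak norm. By Lemma~\ref{rules}(b), passing from scale $r$ to scale $r'$ costs at most $(r'/r)^D$.

Let $S$ and $S'$ be the two sums over $n\leq K$. They agree at scale $\ve$. The regradings add nothing to them, because $R_i$ and $R_i'$ vanish at $\omega=1$. Both sums obey \eqref{flow} and the jump rule up to terms of order greater than $K$, which are $\lesssim\ell_*^{K\bar a}$. Set
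\[
\mathfrak d_{l,j}=\sup_{r\leq\ell}\,(\ve/r)^D\,\|S_{l,j}-S'_{l,j}\|_r .
\]
Subtract the two equations. In each term of the increment of $S_{l,j}-S'_{l,j}$, one of two things happens. Either the factor containing the difference has more than $j$ $\varphi$-legs, or some other factor has a $\varphi$-leg and is therefore $\lesssim\ell_*^{\bar a}$. Hence
\[
\mathfrak d_{l,j}\lesssim\max_{l',\,j'>j}\mathfrak d_{l',j'}+\ell_*^{\bar a}\max_{l',\,j'}\mathfrak d_{l',j'}+\ell_*^{K\bar a},
\]
where the maxima run over finitely many kernels. We know that $\mathfrak d_{l,j}\lesssim\ve^{-C}$, and that $\mathfrak d_{l,j}=0$ for $j>Kj_0$. A downward induction in $j$ improves the first bound by a factor $\ell_*^{\bar a}$, for all $l$ and $j$. Repeating this $K$ times proves the claim.
\end{proof}

\subsection{The canonical regrading}

We define a regrading recursively in $i$. Just before $R_i$ is added, let $B^n_i$ be the source of order $n$ at scale $\ell_i$, minus its bulk part. Put
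\[
R_i=\sum_{n=1}^{n_0}(1-\omega^n)B^n_i .
\]
This moves all low-order boundary sources to order zero. After this step, the source of order zero is
\begin{equation}\label{src}
\delta_{t=0}\otimes(v,w)+\sum_{1\leq i'\leq i}\ \sum_{n=1}^{n_0}B^n_{i'} .
\end{equation}
Its integral over time is a pair $(\phi^v_i,\phi_i^w)$ of measures on $\TT$, which we call the \emph{resummed field}. The component $\phi^v_i$ involves only the particle system.

\begin{definition}
A tame state is \emph{good up to scale $\ell_i$} if, for all $0\leq i'\leq i$,
\begin{equation}\label{good}
\|G_{\ell_{i'}^2}\phi^v_{i'}\|_\infty\leq\fs(\ell_{i'}),\qquad\|G_{\ell_{i'}^2}\phi^w_{i'}\|_\infty\leq\fs\theta(\ell_{i'}).
\end{equation}
It is \emph{good} if this holds up to $\ell_*$.
\end{definition}

\begin{lemma}\label{canon}
Let $0\leq i\leq I$, and let the state be tame and, if $i\geq1$, good up to scale $\ell_{i-1}$. Then the canonical regrading is admissible up to any fixed multiple of $\ell_i$. In that range, $\|B^n_{i'}\|_{\ell_{i'}}\lesssim N^n_{1,0}(\ell_{i'})$ for $1\leq n\leq n_0$.

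Suppose moreover that $h$, $h'$ and the square of the scale used in \eqref{formal} are comparable to $\ell_i^2$. Suppose also that $X^{>\ell}$ and $G*\mathbf f$ are $\lesssim\ell_i^\alpha$ and $\lesssim\fs\theta(\ell_i)$ times $\ell_i$-smooth functions, respectively. Then the formal means of $G_{h'}v(h)$ and $G_{h'}w(h)$ are
\begin{equation}\label{mean}
G_{h+h'}\phi^v_i\qquad\text{and}\qquad G_{h+h'}\phi_i^w+\int_0^hG_{h+h'-t}f_t\,dt ,
\end{equation}
up to errors $\lesssim\ell_i^{\bar a}\fs(\ell_i)$ and $\lesssim\ell_i^{\bar a}\fs\theta(\ell_i)$.
\end{lemma}

\begin{proof}
We treat $v$. For $w$, replace $\fs$ by $\fs\theta$ throughout. We use induction over dyadic scales.

Suppose that the source of order zero has been bounded below the scale $\ell_{i'}$. The term $B^n_{i'}$ consists of the increments over one dyadic step, together with the kernel at scale $\ve$ if $i'=1$. Proposition~\ref{bdry} and induction on $n$ therefore give the bound on $B^n_{i'}$, and admissibility at the orders $1,\dots,n_0$. Each step extends the support in time by $\lesssim\ell_{i'}^2$, so $B^n_{i'}$ is supported in $\{t\lesssim\ell_{i'}^2\}$. In particular, $\phi^v_{i'}-\phi^v_{i'-1}$ has mass $\lesssim\ell_{i'}^{d+\bar a}\fs(\ell_{i'})$ on balls of radius $\ell_{i'}$.

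It remains to bound \eqref{src} at a scale $\ell$, against an $\ell$-smooth function $\psi$ supported in a box of size $\ell$. Replacing $\psi$ by $g=\psi(0,\cdot)$ in the term $B^n_{i'}$ costs a factor $(\ell_{i'}/\ell)^2$. Since $\gamma+2\kappa<2$, the total cost is $\lesssim\ell^{d+\bar a}\fs(\ell)$.

Next, let $\ell_m$ be the largest dyadic scale below $\ell$ at which \eqref{good} is assumed, and write
\[
g=G_{\ell_m^2}g+\sum_{i'<m}G_{\ell_{i'}^2}\big(1-G_{3\ell_{i'}^2}\big)g+\big(1-G_{\ve^2}\big)g .
\]
We pair this with the resummed field at scale $\ell$. In the term with index $i'$, we split that field into $\phi^v_{i'}$ and a remainder. The first part is bounded by \eqref{good}, and the second by the mass bound above. The term thus contributes $\lesssim\ell^d(\ell_{i'}/\ell)^2\fs(\ell_{i'})$. The first term is handled in the same way, and the last one by tameness. If $i=0$, tameness alone suffices. The sum is $\lesssim\ell^d\fs(\ell)$, as required. Every contribution of a term $B^n_{i'}$ carries a spare factor $\ell_*^{\bar a}$, so the constants do not grow during the induction.

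For \eqref{mean}, all terms of positive order in \eqref{formal} are bounded by Proposition~\ref{bdry} and the estimates above. At order zero we replace $\psi_{h,g}$ by its value at $t=0$, as before. The terms $B^n_{i'}$ that reach the cutoff at $t=h$ have $\ell_{i'}\gtrsim\ell_i$, and they are bounded directly.
\end{proof}

\section{Propagation}\label{sec:prop}

\subsection{The initial state and the feedback}

We reveal the initial Poisson configuration gradually. Give its points independent uniform marks in $[-1,0]$. At time $u\in[-1,0]$, let $\eta_u$ consist of the points with mark at most $u$. The remaining points form a Poisson process of intensity $|u|\rho_\ve\ve^{-d}$. We account for them by adding $\delta^{-1}|u|\rho_\ve\int\psi_1(0)$ to $\mathbf I$. Nothing else evolves during this preliminary phase, and it does not count towards the horizon $h$. Section~\ref{sec:bdry} applies without change to these states. At $u=-1$ the state is $v=b$, $w=-b$, where $\rho_\ve=1+\delta b$.

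\begin{lemma}[Initial density]\label{init}
There is a number $b$, independent of $\ve'$, with $|\delta b|\leq\ve^\kappa$, such that at $u=-1$ we have $|\phi_i^v|=|\phi^w_i|\leq\ell_i^{2\kappa}\fs\theta(\ell_i)$ for all $i\leq I$.
\end{lemma}

\begin{proof}
The resummed fields are constant in space and depend continuously on $b$. The sources of the second system vanish, because $F^n$ is odd and the environment is symmetric. So $\phi^w_i=-\phi^v_i$.

Put $b_i=\ell_i^{2\kappa}\fs\theta(\ell_i)$, so that $b_{i+1}=2^{-\gamma}b_i$. Suppose we have an interval of values of $b$ on which $|\phi^v_{i'}|\leq b_{i'}$ for all $i'\leq i$, and at whose endpoints $\phi_i^v=\pm b_i$. For $i=0$ we take $[-b_0,b_0]$. By Lemma~\ref{canon}, $|\phi^w_{i+1}-\phi_i^w|\lesssim\ell_i^{\bar a}\fs\theta(\ell_i)=o(b_i)$ on this interval. The intermediate value theorem gives a subinterval with the same property for $i+1$.
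\end{proof}

Fix $\varsigma\in(0,\frac14)$ with $2^{-\gamma}+\varsigma<1$, and a large integer $M$. Let $\tau=M\ell_*^2$ and $t_j=j\tau$. We also use a \emph{fine grid} of times, with mesh $\ve^{C_2}$, where the integer $C_2$ is large compared with $C_1$.

We say that an \emph{accident} occurs when one of the following happens.
\begin{itemize}
\item There are two jumps of $\eta$ within one interval of the fine grid.
\item Within one such interval, a particle or a conditional mean of the environment moves by $\ve^{C_1}$.
\item The fields $Y_r,Y'_r$ or their conditional means violate the bounds in the definition of tameness.
\end{itemize}
Let $\sigma$ be the first accident, or the first time on the fine grid at which the state is not good, whichever comes first.

We now define the feedback. Fix a smooth function $\vartheta\geq0$ of integral one, supported in $(\frac\tau3,\frac{2\tau}3)$, with $\vartheta\lesssim1/\tau$. If $t_j<\sigma$, set
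\begin{equation}\label{feedback}
f_t=-\varsigma\,\vartheta(t-t_j)\,G_{t-t_j}m^w_j\quad\text{on }[t_j,t_{j+1}],\qquad m_j^w=G_{\ell_*^2}\phi^w_I(t_j).
\end{equation}
Otherwise set $f=0$ on that interval. By \eqref{good}, $|f|\lesssim\ell_*^{-2}\fs\theta(\ell_*)$, which is less than $\ve^{\kappa/2}$. The function $G*\mathbf f$ satisfies the hypothesis of Lemma~\ref{canon}. At any time in $[t_j,t_{j+1}]$, the forcing is known up to time $t_{j+1}+\tau/3$.

The states up to and including time $\sigma$ are tame. The bound on the number of particles follows from \eqref{good} with $i'=0$ and the positivity of $\eta$. The coefficients of $F_{\ve'}$ are $\lesssim\ve^{-(k-j)\gamma}$, so the maximum principle gives $\|v_2\|_\infty\lesssim\ve^{-\gamma}$. Parabolic regularity then shows that $v_2$ changes by less than $\ve^{C_1}$ over one interval of the fine grid.

Up to time $\sigma$, the total jump rate is at most $\ve^{-C}$. The positive part in the immigration rate is inactive, since $\gamma+\alpha>a$. For large $C_2$, Gaussian tail bounds and a union bound show that $\sigma$ is an accident before time $T+1$ with probability at most $\ve$.

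\subsection{Concentration}

At each time $u<\sigma$ of the fine grid, we take the canonical regrading of the current state. We keep it fixed, as a measure on space-time, until the next grid time. By Lemma~\ref{robust} it is admissible throughout this interval, including at time $\sigma$. It is also admissible for the states obtained by one further reaction.

\begin{lemma}\label{conc}
Fix $C_3$. If $K$ is large enough, the following holds. Let $\ell$ be a dyadic scale, at most a fixed multiple of $\ell_*$. Let $u_0$ be a time on the fine grid, let $u_1\geq\max\{u_0,0\}$ satisfy $u_1-\max\{u_0,0\}\leq\ell^2$, and let $h'$ be comparable to $\ell^2$. Let $\fm_u$ be the formal mean of $G_{h'}v(u_1,x)$, computed from the state at time $u$ at scale $\ell$. Then, outside an event of probability $\ve^{C_3}$,
\[
|\fm_u-\fm_{u_0}|\leq\ell^{\kappa/4}\nu(\ell)\,\fs(\ell)\qquad\text{for all }u_0\leq u\leq\min\{u_1,\sigma\}.
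\]
The same holds for $w$, with $\fs\theta$ in place of $\fs$, if the forcing on $[u_0,u_1]$ is known at time $u_0$.
\end{lemma}

\begin{proof}
We treat $v$, whose expansion does not involve $f$. The proof for $w$ is the same. We condition on the state at time $u_0<\sigma$ and on the whole field $X^{>\ell}$. The latter satisfies the bounds of Lemma~\ref{canon} outside an event of probability $O(\ve^\infty)$. For an even integer $p$, put
\[
\mathsf M_u=\sum_{n\leq K}[\omega^n]\,\FE_u\big(G_{h'}v(u_1,x)-\fm_{u_0}\big)^p ,
\]
where $\FE_u$ is the formal expectation from the state at time $u$.

\textbf{Step 1 \textnormal{(size)}.} By \eqref{formal} and Proposition~\ref{bdry}, every coefficient of the $l$-th formal cumulant, $l\geq2$, is
\[
\lesssim\ell^{-l\gamma-\kappa}\nu(\ell)^l\leq S^l,\qquad S=\ell^{\kappa/2}\nu(\ell)\fs(\ell).
\]
The coefficient of order $n$ of any cumulant, including the first, is $\lesssim\ve^{-C}\ell_*^{n\bar a}$. Hence the coefficient of order $n$ of the $p$-th moment is $\lesssim\ve^{-Cp}\ell_*^{n\bar a}$. Also, truncation at order $K$ commutes with products up to an error $\lesssim\ve^{-Cp}\ell_*^{K\bar a}$, which is less than $S^p$ for large $K$. Expanding the moment into cumulants and using Young's inequality, we obtain
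\begin{equation}\label{sandwich}
|\mathsf M_{u_0}|\lesssim S^p,\qquad|\fm_u-\fm_{u_0}|^p-2\mathsf M_u\lesssim S^p\quad(u\leq\sigma).
\end{equation}

\textbf{Step 2 \textnormal{(drift)}.} Consider one interval of the fine grid. The regrading shifts the observable by a constant, and it shifts the $\varphi$-legs by $\sum_i(\Gamma_\ell-\Gamma_{\ell_i})*R_i$. The latter function vanishes for a time $\ve^2$ after the start of the interval. So $\FE_u$ is the conditional expectation of a Duhamel series whose generator at the present time is $\cL_0+\sum_{m\geq1}\omega^m\cL_m$. Here $\cL_0$ is the free evolution, and $\cL_m$ consists of the reactions with rates $\beta^{(m)}$ and the drift $F^m$.

The true generator is the value at $\omega=1$. The drift of $\mathsf M$ therefore telescopes to
\[
\sum_{n\leq K<n+m}\cL_m\,[\omega^n]\,\FE_u(\cdots)^p .
\]
Only a bounded number of $m$ occur. The reactions have total rate at most $\ve^{-C}$, and they lead to states for which Step~1 holds. Each coefficient is a polynomial in $v_2$, and by Lemma~\ref{robust} Step~1 holds on a ball of radius $\ve^{C_1}$ around $v_2$. This bounds its derivative in $v_2$. Altogether, the drift is $\lesssim\ve^{-Cp}\ell_*^{K\bar a}$. In the preliminary phase there is no drift, because $\FE_u$ is then exactly the conditional expectation over the unrevealed points.

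At each grid time before $\sigma$ we change the regrading. By Lemma~\ref{indep}, this changes $\mathsf M$ by $\lesssim\ve^{-Cp}\ell_*^{K\bar a}$. There are at most $2\ve^{-C_2}$ such times.

\textbf{Step 3 \textnormal{(conclusion)}.} For $K$ large in terms of $p$, the errors in Step~2 add up to at most $S^p$. Stop at $u_1$, at $\sigma$, or when the claimed bound first fails, whichever comes first. Optional stopping and \eqref{sandwich} show that the bound fails with probability $\lesssim\ell_*^{\kappa p/4}$. We choose $p$ large, and then $K$.
\end{proof}

\subsection{Damping}

Let $t_*=\ell_*^2/2$ and $\Theta=\fs(\ell_*)/2$. Let $\ell^\sharp$ be the smallest dyadic scale whose square is at least $2\tau$.

\begin{lemma}\label{damp}
For a good state, let $m$ and $m'$ be the formal means of $G_{t_*}v(t_*)$ and $G_{t_*}v(t_*+\tau)$. Compute both at scale $\ell^\sharp$ with the canonical regrading, and assume that $X^{>\ell^\sharp}$ satisfies the bounds of Lemma~\ref{canon}. If $M$ is large and $\|m\|_\infty\leq\Theta$, then $\|m'\|_\infty\leq\Theta-\frac12\tau\Theta^k$.
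\end{lemma}

\begin{proof}
Note that $\tau\Theta^{k-1}\simeq\ell_*^{a-(k-1)\kappa}$. By \eqref{formal}, the difference $(m'-G_\tau m)(x)$ is obtained by testing the kernels with $l=1$ against
\[
\psi(t)=1_{t_*<t\leq t_*+\tau}\,G_{\tau+2t_*-t}(x-\cdot).
\]
The direct contributions of the $R_i$ cancel in the sum over orders. Choose a dyadic scale $r\gtrsim\ell_*$ so small that, on the support of $\psi$, the kernels at scale $r$ are the bulk ones. The terms of order at least two then consist of bulk kernels and of increments at scales between $r$ and $\ell^\sharp$. They are $\lesssim\ell_*^{2\bar a}\Theta=o(\tau\Theta^k)$.

The term of order one is the bulk vertex at scale $r$, with its $\varphi$-legs attached to objects of order zero. Attaching a leg to the environment, or to a term of $\mathbf I$ with $l\geq2$, gains a factor $\nu(\ell_*)\lesssim\ell_*^{\gamma+\alpha}$. Attaching it to the source of order zero substitutes the field $y_t=G_t\phi^v_I$, up to an error $\lesssim\ell_*^{\bar a}\Theta$, by the proof of Lemma~\ref{canon}. By \eqref{appell},
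\[
m'=G_\tau m-\int_{t_*}^{t_*+\tau}G_{\tau+2t_*-t}\big(y_t^k\big)\,dt+o(\tau\Theta^k).
\]

By \eqref{mean}, $y_{2t_*}=m+o(\Theta)$. Hence $|y_t|\leq\Theta(1+o(1))$ for $t\geq2t_*$, and for these $t$,
\[
y_t^k\geq\Theta^k-k\Theta^{k-1}(\Theta-y_t)-o(\Theta^k),\qquad G_{\tau+2t_*-t}\,y_t=G_\tau m+o(\Theta).
\]
For $t\in[t_*,2t_*]$, the bound \eqref{good} at scale $\ell_*/2$ gives $|y_t|\leq8\Theta$. Therefore
\[
m'\leq\Theta-\big(1-k\tau\Theta^{k-1}\big)(\Theta-G_\tau m)-\Big(1-\frac{1+8^k}{M}-o(1)\Big)\tau\Theta^k .
\]
Since $G_\tau m\leq\Theta$, this is at most $\Theta-\frac12\tau\Theta^k$ for large $M$. The lower bound is symmetric.
\end{proof}

\subsection{Proof of Proposition~\ref{track}}

We apply Lemma~\ref{conc} for all dyadic scales, all pairs of times on the fine grid up to $T+1$, and all $x$ in a net of mesh $\ve^C$. The formal means are Lipschitz in $x$ with constant $\lesssim\ve^{-C}$, so the net suffices. There are polynomially many cases. For large $C_3$, with probability at least $1-2\ve$, all the estimates hold and $\sigma$ is not an accident before $T+1$. We work on this event.

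\textbf{Step 1 \textnormal{(the top scale)}.} Let $m_j$ be the function $m$ of Lemma~\ref{damp} for the state at time $t_j$. We claim that
\begin{equation}\label{top}
\|m_j\|_\infty\leq\Theta,\qquad\|m^w_j\|_\infty\leq\Theta\,\theta(\ell_*)\qquad\text{whenever }t_j<\sigma,\ t_j\leq T .
\end{equation}
For $j=0$ this follows from Lemma~\ref{init}, \eqref{mean}, and Lemma~\ref{conc} with $u_0=-1$.

By Lemma~\ref{conc}, $m_{j+1}$ differs from the function $m'$ at time $t_j$ by $\lesssim\ell_*^{\gamma+\alpha}\Theta$. This is $o(\tau\Theta^k)$, because $\gamma+\alpha>a$. Lemma~\ref{damp} thus propagates the first bound.

For the second bound, apply Lemma~\ref{conc} to $G_{t_*}w(t_{j+1}+t_*)$. Using \eqref{mean} at the times $t_j$ and $t_{j+1}$, together with \eqref{feedback}, we get
\[
m^w_{j+1}=\big(G_\tau-\varsigma G_{\tau+\ell_*^2}\big)m_j^w+o\big(\Theta\theta(\ell_*)\big).
\]
The kernel in brackets has $L^1$ norm at most $1-\varsigma+C\varsigma/M\leq1-\varsigma/2$. This proves \eqref{top}.

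\textbf{Step 2 \textnormal{(the states remain good)}.} Suppose that $\sigma\leq T$. Then $\sigma$ is a grid time, and \eqref{good} fails at time $\sigma$. Let $\ell=\ell_i$ be the smallest scale at which it fails.

By Lemma~\ref{canon}, the canonical regrading at time $\sigma$ is admissible up to any fixed multiple of $\ell$. By Lemma~\ref{indep}, we may use it in place of the regrading from the previous grid time. So by \eqref{mean}, the formal mean at time $\sigma$ of $G_{\ell^2/2}\,v(\sigma_++\ell^2/2)$ equals $G_{\ell^2}\phi^v_i(\sigma)+o(\fs(\ell))$. By Lemma~\ref{conc}, this formal mean is within $o(\fs(\ell))$ of its value at an earlier time $u_0$. We choose $u_0$ as follows.
\begin{itemize}
\item If $i<I$ and $\sigma\geq3\ell^2$, take $u_0=\sigma-3\ell^2$. The earlier value is $G_{4\ell^2}\phi^v_{i+1}(u_0)+o(\fs(\ell))$. By \eqref{good}, this is at most $(2^{-\gamma}+o(1))\fs(\ell)$.
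\item If $i=I$ and $\sigma>0$, let $u_0$ be the last time $t_j$ before $\sigma$. By \eqref{top}, the earlier value is at most $(\frac12+o(1))\fs(\ell)$.
\item In the remaining cases, take $u_0=-1$. The earlier value is $o(\fs(\ell))$ by Lemma~\ref{init}.
\end{itemize}
The same argument applies to $w$, with $\fs\theta$ in place of $\fs$. In each case the forcing is known at time $u_0$, and its contribution on $[u_0,\sigma]$ is at most $\varsigma\fs\theta(\ell)$. By the choice of $\varsigma$, both bounds in \eqref{good} hold at scale $\ell$. This is a contradiction, so $\sigma>T$. In particular, there is no explosion before time $T$.

\textbf{Step 3 \textnormal{(the actual fields)}.} Fix $t\in[\ell_*^2,T]$. For each dyadic $\ell\leq\ell_*$, apply Lemma~\ref{conc} with $u_1=t$, $h'=\ell^2$, and a grid time $u_0\in[t-\ell^2,t-\ell^2/2]$. At time $u=t$ the formal mean is the actual value of the field, because the $R_i$ cancel in the sum over orders. By \eqref{mean} and \eqref{good}, outside a further event of probability $\ve$,
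\[
\|G_{\ell^2}v(t)\|_\infty\lesssim\fs(\ell),\qquad\|G_{\ell^2}w(t)\|_\infty\lesssim\fs\theta(\ell).
\]
Decompose a test function $g\in C^2(\TT)$ as in the proof of Lemma~\ref{canon}, and use tameness below the scale $\ve$. This gives
\[
|\la g,w(t)\ra|\lesssim\Big(\fs\theta(\ell_*)+\sum_{i\leq I}\ell_i^2\,\fs\theta(\ell_i)\Big)\|g\|_{C^2}\lesssim\ve^\kappa\ell_*^{-2}\,\|g\|_{C^2},
\]
and $H^D$ embeds into $C^2$.

Finally, $\Psi-\varphi^\ve=w-(X^\ve-X^{\ve'})$. The last term is either $0$ or $X_\ve$, and
\[
\EE\|X_r(t)\|_{H^{-D}}^2\lesssim r^{2\alpha+d}\leq r^2 .
\]
By Chebyshev's inequality, $\|\Psi_t-\varphi_t^\ve\|_{H^{-D}}\leq\ve^{\kappa/2}$ outside a further event of probability $\ve$. The same moment bound shows that $|\int X^{\ve'}(t)|\leq\ell_*^{-1}$ outside an event of probability $\lesssim\ell_*^2$. Since $|\int(v+w)(t)|\lesssim\fs(\ell_*)$ and $\gamma+\kappa<1$, we obtain $|\int\Psi_t|\leq\ell_*^{-2}$. The exceptional events have total probability less than $\ell_*$. This proves Proposition~\ref{track}, and with it Theorem~\ref{main}.\qed

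\end{document}
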